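\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem*{notation}{Notation}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\hgt}{ht}

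\title[Symbolic $F$-splitting and log canonical centers]{Symbolic $F$-splitting and log canonical centers in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a divisor over a complex affine klt variety. We prove that if $E$ is compatible with a Frobenius splitting on a dense set of reductions, then $E$ is a log canonical place of a boundary in characteristic zero. Along the way we prove that every ideal of dense symbolic $F$-split type has a finitely generated symbolic Rees algebra. We also obtain a partial answer, valid in all dimensions, to a problem of Hara and Watanabe on non-$\Q$-Gorenstein singularities.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{symbolic Rees algebra} of a radical ideal $I$ is the graded ring $\bigoplus_{n\ge0}I^{(n)}$ formed by the symbolic powers of $I$. It need not be finitely generated, and one would like to know when reduction modulo $p$ can detect finite generation. The following results form the background.
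\begin{enumerate}
\item Roberts \cite{Rob} found a prime ideal in a complex polynomial ring whose symbolic Rees algebra is not finitely generated. Goto, Nishida and Watanabe \cite{GNW} found monomial space curves for which the algebra is finitely generated in every positive characteristic but not in characteristic zero. Thus finite generation by itself does not lift.
\item De Stefani, Monta\~no and N\'u\~nez-Betancourt \cite{DMN} introduced \emph{symbolic $F$-split} ideals, for which some Frobenius splitting respects the symbolic filtration. Squarefree monomial ideals and the classical determinantal ideals are examples. The corresponding geometric condition goes back to Lakshmibai, Mehta and Parameswaran \cite{LMP}. Finite generation in positive characteristic is studied by Frobenius methods in \cite[Section 6]{Reg}.
\item In characteristic zero, the minimal model program \cite{BCHM} gives finite generation for divisors of log discrepancy less than one with respect to a klt pair. Blum \cite{Blu} applied this to divisors computing log canonical thresholds.
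\end{enumerate}

We show that symbolic $F$-splitting modulo $p$ does force finite generation in characteristic zero. The splittings at different primes may be unrelated, and no bound on their degrees is assumed.

\begin{thm}\label{thm:symbolic}
Let $X=\Spec S$ be a complex affine klt variety, and let $I$ be a nonzero proper radical ideal whose minimal primes lie in the smooth locus of $X$. Suppose that $I$ is of dense symbolic $F$-split type.
\begin{enumerate}
\item The $S$-algebra $\bigoplus_{n\ge0}I^{(n)}$ is finitely generated.
\item There is an effective $\Q$-Cartier $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and $\ord_P\Delta=\hgt P$ for every minimal prime $P$ of $I$. In particular, every component of $V(I)$ is a log canonical center.
\item On a dense open set of reductions, the formation of $I^{(n)}$ commutes with reduction for all $n$ simultaneously.
\end{enumerate}
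\end{thm}

For homogeneous ideals, finite generation can be tested at a single prime, which may be small, once one explicit symbolic power is known to have good reduction. See Theorem \ref{thm:oneprime}.

Our second subject is a problem of Hara and Watanabe \cite{HW}, whose global form is due to Schwede and Smith \cite{SS}. It asks whether a normal singularity of strongly $F$-regular type is of klt type. The companion question asks whether dense $F$-pure type implies log canonical type. The $\Q$-Gorenstein case was settled in \cite{HW}. Further results are known for finitely generated anticanonical algebras \cite{CEMS}, for Mori dream spaces \cite{GOST} and for projective surfaces \cite{GT}. Ajit and Apsley \cite{AA} proved that klt type is equivalent to a uniform positive lower bound on the $F$-signatures of the reductions.

We treat singularities whose splittings come from splittings of a klt ambient space that are compatible with a fixed divisor over it. The terminology is explained in Definition \ref{def:compatible}.

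\begin{thm}\label{thm:centers}
Let $X$ be a complex affine klt variety and $E$ a divisor over $X$ with center $Z$.
\begin{enumerate}
\item If $(X;E)$ is of dense $F$-split type, then $E$ is a log canonical place of a log canonical pair $(X,\Delta)$, and the normalization of $Z$ is of log canonical type.
\item If $(X;E)$ is of dense $F$-regular type, then $Z$ is normal and of klt type.
\end{enumerate}
\end{thm}

No condition is imposed on the dimension of $Z$, on its anticanonical algebra or on its $F$-signatures. For example, if $P$ is a prime of dense symbolic $F$-split type in a complex polynomial ring $S$ and $S/P$ is normal, then $S/P$ is of log canonical type. Theorem \ref{thm:centers} does \emph{not} settle the problem of Hara and Watanabe in general, since an $F$-pure quotient of a polynomial ring need not be symbolic $F$-split \cite{DMN}.

The proofs have two steps. Taking Frobenius roots converts a splitting, whose complexity grows with $p$, into sections of a sheaf that does not depend on $p$. These sections lift, and give boundaries in characteristic zero with almost the required multiplicities. A log canonical place has log discrepancy $0$, whereas the minimal model program only requires log discrepancy less than $1$. The approximate boundaries are therefore enough for finite generation, and finite generation then removes the error.

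Section 2 contains the definitions. Section 3 proves the threshold estimate. Finite generation is established in Section 4, and the centers are studied in Section 5.

\begin{notation}
Varieties are irreducible, and $\N$ contains $0$. In characteristic $p$, we write $q=p^e$. A \emph{divisor over} $X$ is a prime divisor on a normal variety that is proper and birational over $X$.
\end{notation}

\section{Preliminaries}

\subsection{Singularities of pairs}
Let $X=\Spec S$ be a normal affine variety with $K_X$ $\Q$-Cartier. We write $A_X(E)$ for the log discrepancy of a divisor $E$ over $X$. If $X$ is klt and $\ba\ne0$ is an ideal, then
\[
\lct(\ba)=\inf_E\frac{A_X(E)}{\ord_E\ba}.
\]
For $t>0$, the log discrepancy of $E$ with respect to $(X,\ba^t)$ is $A_X(E)-t\ord_E\ba$. A divisor of log discrepancy zero is a \emph{log canonical place}, and its center is a \emph{log canonical center}. If $P\neq 0$ is a prime with $S_P$ regular, then the $P$-adic order $\ord_P$ is the valuation of a divisor $E_P$ over $X$. It satisfies
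\[
A_X(E_P)=\hgt P,\qquad P^{(n)}=\{f\in S\mid \ord_Pf\ge n\}.
\]

A normal affine variety $Z$ is of \emph{klt type}, respectively \emph{log canonical type}, if $(Z,\Delta_Z)$ is klt, respectively log canonical, for some effective $\Q$-divisor $\Delta_Z$.

\begin{rem}\label{rem:bertini}
Work over $\C$. Let $t>0$ be rational, let $k>t$ be an integer, and let $g$ be a general linear combination of generators of $\ba^k$. Put $\Delta=(t/k)\Div(g)$. Then $\ord_E\Delta\ge t\ord_E\ba$ for all $E$. If $(X,\ba^t)$ is klt or log canonical, then so is $(X,\Delta)$, with the same log canonical places. This follows from Bertini's theorem on a log resolution of $\ba$.
\end{rem}

\subsection{Splittings compatible with a divisor}
Let $X=\Spec S$ be a normal affine variety over a perfect field of characteristic $p$, with function field $K$. Every $\varphi\in\Hom_S(F^e_*S,S)$ extends uniquely to a $K$-linear map $F^e_*K\to K$. We always take $e\ge1$, and call $\varphi$ a \emph{splitting} if $\varphi(F^e_*1)=1$. For a divisor $E$ over $X$, let $(\cO_E,\m_E)$ be its valuation ring.

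\begin{defn}\label{def:compatible}
The map $\varphi$ is \emph{compatible with $E$} if $\varphi(F^e_*\m_E)\subseteq\m_E$. Let $P=\m_E\cap S$.
\begin{enumerate}
\item $(X;E)$ is \emph{$F$-split} if some splitting is compatible with $E$.
\item $(X;E)$ is \emph{$F$-regular} if, for every $c\in S\setminus P$, there are $e$ and a map $\varphi\in\Hom_S(F^e_*S,S)$ compatible with $E$ such that $\varphi(F^e_*c)=1$.
\end{enumerate}
\end{defn}

A compatible map descends to $S/P$. Hence (1) implies that $S/P$ is $F$-pure, and (2) implies that $S/P$ is strongly $F$-regular.

\begin{defn}[\cite{DMN}]\label{def:symbolic}
A radical ideal $I$ is \emph{symbolic $F$-split} if there is a splitting $\varphi\colon F_*S\to S$ with $\varphi(F_*I^{(np+1)})\subseteq I^{(n+1)}$ for all $n\ge0$.
\end{defn}

\begin{lem}\label{lem:symbolic}
Let $I\neq0$ and $\varphi$ be as in Definition \ref{def:symbolic}, and let $P$ be a minimal prime of $I$ with $S_P$ regular. Then $\varphi$ is compatible with $E_P$.
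\end{lem}

\begin{proof}
Localizing gives $\varphi(F_*P^{np+1}S_P)\subseteq P^{n+1}S_P$. Let $f,g\in S$ satisfy $\ord_Pf>\ord_Pg=n$. Then $\ord_P(fg^{p-1})\ge np+1$, so
\[
\varphi(F_*(f/g))=g^{-1}\varphi(F_*(fg^{p-1}))
\]
has positive order.
\end{proof}

A nonzero $\varphi\in\Hom_S(F^e_*S,S)$ determines an effective $\Q$-divisor $\Delta_\varphi$ with $(q-1)(K_X+\Delta_\varphi)\sim0$; see \cite[Section 3]{Sch}. The next lemma is the computation underlying \cite[Theorem 3.3]{HW}.

\begin{lem}\label{lem:discrepancy}
Suppose that $K_X$ is $\Q$-Cartier, and let $E$ be any divisor over $X$.
\begin{enumerate}
\item $\varphi$ is compatible with $E$ if and only if $\ord_E\Delta_\varphi\ge A_X(E)$.
\item If $\varphi(F^e_*c)=1$, then $\ord_E\Delta_\varphi+\ord_E(c)/(q-1)\le A_X(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be a uniformizer of $\cO_E$, and let $\Phi$ generate $\Hom_{\cO_E}(F^e_*\cO_E,\cO_E)$ over $F^e_*\cO_E$. On a birational model, $\varphi$ corresponds to the crepant pullback of $\Delta_\varphi$. Thus $\varphi(F^e_*x)=\Phi(F^e_*(uz^bx))$ for a unit $u$, where
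\[
b=(q-1)\bigl(1-A_X(E)+\ord_E\Delta_\varphi\bigr).
\]
We have $\Phi(F^e_*(z^j\cO_E))=z^{\lfloor j/q\rfloor}\cO_E$ for all $j\in\Z$. So compatibility means $b+1\ge q$, and $\varphi(F^e_*c)=1$ forces $b+\ord_Ec\le q-1$.
\end{proof}

\subsection{Reduction modulo $p$}
Finitely many complex varieties, morphisms, divisors and coherent sheaves can be defined over a finitely generated $\Z$-subalgebra $\Lambda$ of $\C$. We call such a choice a \emph{model}, and use the subscript $\mu$ for the fiber over a closed point $\mu\in\Spec\Lambda$. The data are of \emph{dense $\mathcal P$ type} if the fibers have property $\mathcal P$ for a Zariski dense set of $\mu$.

The conditions we consider persist when $\Lambda$ is enlarged, so we may add finitely many objects to a model at any time. A statement holds for \emph{general} $\mu$ if it holds on a dense open subset of $\Spec\Lambda$. Integrality, normality, smoothness and birationality pass to general fibers. The same is true of the log discrepancy of a fixed divisor and of the order of a fixed ideal along it. By generic flatness, the cohomology of a fixed coherent sheaf on a variety projective over an affine variety commutes with passage to a general fiber.

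\section{Thresholds of valuation ideals}

We work with a condition slightly more general than compatibility.

\begin{setting}\label{setting}
The following data are given:
\begin{enumerate}
\item a complex affine klt variety $X=\Spec S$ of dimension $d$;
\item distinct divisors $E_1,\dots,E_r$ over $X$;
\item positive rational numbers $b_1,\dots,b_r$.
\end{enumerate}
We assume that, for a dense set of $\mu$, there is a splitting $\varphi$ of $X_\mu$ such that $\ord_{E_{i,\mu}}\Delta_\varphi\ge b_i$ for all $i$. For $m\in\N$, put
\[
\ba_m=\{f\in S\mid \ord_{E_i}f\ge mb_i\text{ for all }i\}.
\]
\end{setting}

The proof of the next proposition uses the global generation argument for test ideals, as in Musta\c{t}\u{a}'s work \cite{Mus}. A related passage from splittings to log discrepancies appears in \cite[Section 3]{AA}.

\begin{prop}\label{prop:threshold}
In Setting \ref{setting}, there are positive integers $n$ and $\lambda$ such that all $nb_i$ are integers and
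\[
\lct(\ba_m)\ge\frac1{m+\lambda}
\]
for every positive multiple $m$ of $n$.
\end{prop}

\begin{proof}
It suffices to treat each member of a finite affine open cover of $X$, discarding the $E_i$ whose centers miss it. We may therefore choose $n$ with $nK_X\sim0$ and all $nb_i\in\Z$.

Let $\pi\colon Y\to X$ be a projective resolution on which every $E_i$ is a divisor, and put $G=\sum b_iE_i$. Fix a very ample divisor $B$ on $Y$. Since $X$ is affine and $\pi$ is birational, every line bundle on $Y$ has a nonzero section. Hence we can choose
\[
0\le H\sim K_Y+(d+1)B\qquad\text{and}\qquad 0\ne c\in S\ \text{ with }\ \Div_Y(c)\ge H.
\]
Since $X$ is klt, there is a positive integer $\lambda$ with $\ord_Vc\le\lambda A_X(V)$ for every divisor $V$ over $X$. None of these choices depends on $m$.

Now fix a positive multiple $m$ of $n$ and a divisor $V$ over $X$. We must show that
\begin{equation}\label{eq:goal}
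\ord_V\ba_m\le(m+\lambda)A_X(V).
\end{equation}
Regarding sections as rational functions, we have
\begin{equation}\label{eq:inclusion}
c\cdot H^0(Y,\cO_Y(H-mG))\subseteq\ba_m.
\end{equation}
Include all these data in a model. For general $\mu$, the inclusion \eqref{eq:inclusion} holds on $Y_\mu$, with the reduction of $\ba_m$ on the right. The numbers $\ord_V\ba_m$, $\ord_Vc$ and $A_X(V)$ are also unchanged. Choose such a $\mu$ at which there is a splitting $\varphi\colon F^{e_0}_*S_\mu\to S_\mu$ as in Setting \ref{setting}. For the rest of the proof we work on this fiber and omit $\mu$.

The $\Q$-divisor $D=\pi^*\Delta_\varphi-G$ is effective. Let $e$ be a multiple of $e_0$. Since $m(q-1)\Delta_\varphi$ is principal, $\Gamma=m(q-1)D$ is an effective Cartier divisor, and
\[
\Gamma\sim-(q-1)mG.
\]
Define an ideal sheaf $J$ on $Y$ by requiring that $J\omega_Y$ be the image of the trace map $F^e_*(\omega_Y(-\Gamma))\to\omega_Y$. Locally, $J$ is generated by the coordinates of $F^e_*\gamma$ in a basis of $F^e_*\cO_Y$, where $\gamma$ is an equation of $\Gamma$. Therefore $\cO_Y(-\Gamma)\subseteq J^{[q]}$, and
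\begin{equation}\label{eq:order}
\ord_VJ\le q^{-1}\ord_V\Gamma\le m\ord_VD.
\end{equation}

Tensoring the trace map with $\cO_Y((d+1)B-mG)$ gives a surjection
\[
\mathcal G:=F^e_*\cO_Y\bigl(K_Y-mG+q(d+1)B\bigr)\longrightarrow J\otimes\cO_Y(H-mG).
\]
For $1\le i\le d$ and $e\gg0$, Serre vanishing gives
\[
H^i(Y,\mathcal G(-iB))=H^i\bigl(Y,\cO_Y(K_Y-mG+q(d+1-i)B)\bigr)=0,
\]
and cohomology in degrees greater than $d$ vanishes as well. By Castelnuovo--Mumford regularity, $\mathcal G$ is globally generated. Hence so is its quotient $J\otimes\cO_Y(H-mG)$. Thus there is a rational function $s\in H^0(Y,\cO_Y(H-mG))$ with
\[
\ord_Vs=\ord_VJ+m\ord_VG-\ord_VH.
\]
By \eqref{eq:order} and Lemma \ref{lem:discrepancy}(2),
\[
\ord_Vs\le m\ord_V(D+G)=m\ord_V\Delta_\varphi\le mA_X(V).
\]
Since $cs\in\ba_m$ by \eqref{eq:inclusion}, this proves \eqref{eq:goal}.
\end{proof}

\section{Finite generation}

For divisors $E_1,\dots,E_r$ over $X=\Spec S$, put
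\[
\cR(E_1,\dots,E_r)=\bigoplus_{(n_1,\dots,n_r)\in\N^r}\{f\in S\mid\ord_{E_i}f\ge n_i\text{ for all }i\}.
\]
The following consequence of \cite{BCHM} is well known; compare \cite{Blu}.

\begin{lem}\label{lem:bchm}
Let $X$ be a complex affine klt variety, $\ba$ a nonzero ideal and $t>0$ a rational number. Suppose that $(X,\ba^t)$ is klt and that $A_X(E_i)-t\ord_{E_i}\ba<1$ for all $i$. Then $\cR(E_1,\dots,E_r)$ is finitely generated over $S$.
\end{lem}

\begin{proof}
By Remark \ref{rem:bertini}, there is a klt pair $(X,\Theta)$ for which every $E_i$ has log discrepancy less than one. The assertion is local on $X$, so we may assume $K_X+\Theta\sim_\Q0$. By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $X'\to X$, with $X'$ $\Q$-factorial, whose exceptional divisors are precisely the exceptional $E_i$. The crepant pullback $\Theta'$ is effective and contains every $E_i$ with positive coefficient.

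As $X'$ is birational over an affine variety, we can write $0\sim_\Q M+C$ with $M$ a general ample $\Q$-divisor and $C\ge0$. For small rational $\delta,\varepsilon>0$, the divisors
\[
\Theta_i=\Theta'+\delta(M+C)-\varepsilon E_i
\]
are klt boundaries containing $\delta M$, and $K_{X'}+\Theta_i\sim_\Q-\varepsilon E_i$. By \cite[Corollary 1.1.9]{BCHM}, the multisection ring of the divisors $K_{X'}+\Theta_i$ is finitely generated. So a Veronese subring of finite index in the domain $\cR(E_1,\dots,E_r)$ is finitely generated, and hence so is $\cR(E_1,\dots,E_r)$.
\end{proof}

\begin{thm}\label{thm:lifting}
In Setting \ref{setting}, suppose that $b_i>A_X(E_i)-1$ for all $i$.
\begin{enumerate}
\item $\cR(E_1,\dots,E_r)$ is finitely generated over $S$.
\item There is $m\ge1$ such that $\ba_{km}=\ba_m^k$ for all $k\ge1$ and $(X,\ba_m^{1/m})$ is log canonical.
\item There is a log canonical pair $(X,\Delta)$ with $\ord_{E_i}\Delta\ge b_i$ for all $i$.
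\end{enumerate}
\end{thm}

\begin{proof}
Take $n$ and $\lambda$ from Proposition \ref{prop:threshold}. For a positive multiple $m$ of $n$, put $t=1/(m+\lambda+1)$. Then $(X,\ba_m^t)$ is klt, and
\[
A_X(E_i)-t\ord_{E_i}\ba_m\le A_X(E_i)-\frac{m}{m+\lambda+1}\,b_i.
\]
The right-hand side is less than one when $m$ is large. Lemma \ref{lem:bchm} gives (1).

The algebra $\bigoplus_k\ba_{kn}$ is the Veronese subring of $\cR(E_1,\dots,E_r)$ along the vector $(nb_1,\dots,nb_r)$, so it is finitely generated. Thus there is a positive multiple $m$ of $n$ with $\ba_{km}=\ba_m^k$ for all $k$. A second use of Proposition \ref{prop:threshold} gives
\[
\lct(\ba_m)=k\lct(\ba_{km})\ge\frac{k}{km+\lambda}
\]
for every $k\ge1$. Hence $\lct(\ba_m)\ge1/m$, which proves (2). Part (3) follows from Remark \ref{rem:bertini}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symbolic}]
Let $P_1,\dots,P_r$ be the minimal primes of $I$. Put $E_i=E_{P_i}$ and $b_i=\hgt P_i=A_X(E_i)$. For general $\mu$, the minimal primes of $I_\mu$ are the $P_{i,\mu}$, they lie in the smooth locus, and $E_{i,\mu}=E_{P_{i,\mu}}$. By Lemmas \ref{lem:symbolic} and \ref{lem:discrepancy}(1), we are in Setting \ref{setting}, and Theorem \ref{thm:lifting} applies.

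The symbolic Rees algebra is the diagonal subring of $\cR(E_1,\dots,E_r)$, which gives (1). The boundary in Theorem \ref{thm:lifting}(3) satisfies $\ord_{P_i}\Delta\ge\hgt P_i$. Equality holds because the pair is log canonical, which gives (2).

For (3), consider the extended algebra
\[
T=\bigoplus_{n\in\Z}I^{(n)}u^{-n}\subseteq S[u,u^{-1}],
\]
where $I^{(n)}=S$ for $n\le0$. It is finitely generated by (1). Choose $s\in S$ outside every $P_i$ such that $S_s$ and $(S/I)_s$ are smooth. Since $s$ is a nonzerodivisor on each $S/I^{(n)}$, the sequence $u,s$ is regular on $T$. Moreover, $T_u=S[u,u^{-1}]$, and $T_s$ is the ordinary extended Rees algebra of $I_s$.

Choose a graded model of $T$. By generic flatness, these three facts hold for $T_\mu$ when $\mu$ is general. We may also assume that $(S_\mu)_s$ and $(S_\mu/I_\mu)_s$ are smooth and that $s$ lies in no minimal prime of $I_\mu$. It follows that $T_\mu=\bigoplus J_nu^{-n}$ for ideals $J_n\subseteq S_\mu$, which are the reductions of the $I^{(n)}$. The element $s$ is a nonzerodivisor on every $J_n/J_{n+1}$, hence on every $S_\mu/J_n$. Therefore
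\[
J_n=(I_\mu^n)_s\cap S_\mu=I_\mu^{(n)}
\]
for all $n\geq 0$.
\end{proof}

Finite generation used only one of the ideals $\ba_m$. In a polynomial ring that ideal can be named, and one prime is then sufficient.

\begin{thm}\label{thm:oneprime}
Let $I\subset\Q[x_1,\dots,x_d]$ be a homogeneous radical ideal all of whose minimal primes have height $h\ge1$, and put $n=(h-1)^2+1$. For a prime $p$, let $I_p$ and $J_p$ be the images in $\F_p[x]$ of $I\cap\Z[x]$ and $I^{(n)}\cap\Z[x]$. Suppose that, for one $p$,
\begin{enumerate}
\item $I_p$ is radical, has all its minimal primes of height $h$, and is symbolic $F$-split;
\item $J_p=I_p^{(n)}$.
\end{enumerate}
Then the symbolic Rees algebra of $I$ is finitely generated.
\end{thm}

\begin{proof}
Put $\m=(x_1,\dots,x_d)$, and let $\varphi$ be a splitting as in Definition \ref{def:symbolic}. Its $e$-th iterate is the trace map of $\F_p[x]$ precomposed with multiplication by a polynomial $f$. We have $f\notin\m^{[q]}$ because this iterate is a splitting. Its boundary is $\Div(f)/(q-1)$, so Lemmas \ref{lem:symbolic} and \ref{lem:discrepancy}(1) give $f\in I_p^{(h(q-1))}$.

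Hochster and Huneke \cite[Theorem 1.1]{HH} proved that $I_p^{(k(n+h-1))}\subseteq(I_p^{(n)})^k$ for all $k$. Thus $J_p^k\not\subseteq\m^{[q]}$ for $k=\lfloor h(q-1)/(n+h-1)\rfloor$. Letting $e$ grow, we see that the $F$-pure threshold of $J_p$ at the origin is at least
\[
\theta=\frac{h}{n+h-1}.
\]
The $F$-pure threshold is at most the log canonical threshold in characteristic $p$ \cite{TW}. By Zhu \cite{Zhu}, for an ideal of $\Z[x]$ vanishing at the origin and for every prime $p$, the log canonical threshold of its reduction at the origin is at most that in characteristic zero. Since $I^{(n)}$ is homogeneous, we obtain $\lct(I^{(n)}\C[x])\ge\theta$. Now
\[
h-n\theta=\frac{h(h-1)}{h(h-1)+1}<1.
\]
Apply Lemma \ref{lem:bchm} to the divisors $E_P$, where $P$ runs over the minimal primes of $I\C[x]$, with $\ba=I^{(n)}\C[x]$ and $t<\theta$ close to $\theta$. It gives finite generation over $\C$. Symbolic powers of $I$ commute with this field extension, so finite generation descends to $\Q$.
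\end{proof}

\section{Singularities of the centers}

We use the following forms of subadjunction.

\begin{prop}\label{prop:subadjunction}
Let $(X,\Delta)$ be a complex affine log canonical pair with rational boundary, and let $Z$ be a log canonical center.
\begin{enumerate}
\item The normalization $Z^\nu$ is of log canonical type.
\item If $Z$ is a minimal log canonical center, then $Z$ is normal and of klt type.
\end{enumerate}
\end{prop}

\begin{proof}
Part (2) is Kawamata's subadjunction in the form given by Fujino and Gongyo \cite[Theorem 7.2]{FG}.

For (1), take a dlt modification of $(X,\Delta)$ and a log canonical center $V$ on it that maps onto $Z$. Adjunction gives a dlt pair $(V,\Delta_V)$ such that $K_V+\Delta_V$ is $\Q$-linearly equivalent to the pullback of $K_X+\Delta$. Let $V\to W\to Z^\nu$ be the Stein factorization. The canonical bundle formula for $V\to W$ gives a generalized log canonical pair on $W$. Its moduli part is b-semiample by the theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}. Replacing the moduli part by a general effective member, we obtain a log canonical pair $(W,\Delta_W)$ with $K_W+\Delta_W$ $\Q$-linearly equivalent to a pullback from $Z^\nu$. Such a pair descends along the finite morphism $W\to Z^\nu$ to a log canonical pair on $Z^\nu$, by \cite[Lemma 1.1]{FG}.
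\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centers}]
Write $X=\Spec S$ and put $b=A_X(E)$. Under either hypothesis, Lemma \ref{lem:discrepancy}(1) places $(X,E,b)$ in Setting \ref{setting}. Choose $m$ as in Theorem \ref{thm:lifting}(2), and put $\ba=\ba_m$. The pair $(X,\ba^{1/m})$ is log canonical and $\ord_E\ba\ge mb$. Hence $\ord_E\ba=mb$, and $E$ is a log canonical place. By Remark \ref{rem:bertini}, there is a log canonical pair $(X,\Delta)$ with the same log canonical places. Proposition \ref{prop:subadjunction}(1) now proves (1).

For (2), it suffices by Proposition \ref{prop:subadjunction}(2) to show that every log canonical center of $(X,\ba^{1/m})$ contains $Z$. Suppose that $V$ is a log canonical place whose center does not contain $Z$. Then
\[
\ord_V\ba=mA_X(V),
\]
and there is $c\in S$ with $\ord_Vc>0$ and $\ord_Ec=0$.

For every $k$, we have $\ba^k=\{f\in S\mid\ord_Ef\ge kmb\}$. Thus $\ord_E$ is the only Rees valuation of $\ba$. On the normalized blow-up $\sigma\colon X^+\to X$ of $\ba$, this means that
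\begin{equation}\label{eq:blowup}
\ba\cO_{X^+}=\cO_{X^+}(-mbE),
\end{equation}
and $mbE$ is Cartier.

Include $X^+$, $\ba$, $V$ and $c$ in a model. For general $\mu$, the variety $X^+_\mu$ is normal, $E_\mu$ is a prime divisor, \eqref{eq:blowup} holds, and the orders and log discrepancies above are unchanged. Choose such a $\mu$ for which $(X_\mu;E_\mu)$ is $F$-regular, and omit it from the notation.

There is a map $\varphi$ compatible with $E$ such that $\varphi(F^e_*c)=1$. By Lemma \ref{lem:discrepancy}(1), the $\Q$-Cartier divisor $\sigma^*\Delta_\varphi-bE$ on $X^+$ is effective. Together with \eqref{eq:blowup}, this gives
\[
\ord_V\Delta_\varphi\ge\frac1m\ord_V\ba=A_X(V).
\]
But $\ord_Vc>0$, so Lemma \ref{lem:discrepancy}(2) gives $\ord_V\Delta_\varphi<A_X(V)$. This contradiction proves (2).
\end{proof}

\begin{rem}
The restriction to compatible maps is the obstacle to applying Theorem \ref{thm:centers} to an arbitrary embedding in affine space. Let $S$ be a polynomial ring in characteristic $p$, and let $y_1,\dots,y_h$ be a regular system of parameters of $S_P$. By Fedder's description, the maps that descend to $S/P$ correspond, at $P$, to the ideal
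\[
\bigl((y_1\cdots y_h)^{q-1},\,y_1^q,\dots,y_h^q\bigr).
\]
The maps compatible with $E_P$ correspond to $(y_1,\dots,y_h)^{h(q-1)}$. A splitting of $S/P$ always lifts to the first ideal, but it need not have a lift that is regular on $\Spec S$ and lies in the second. We do not know how to treat that case.
\end{rem}

\begin{thebibliography}{BCHM}

\bibitem[AA]{AA}
R.~Ajit and D.~Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.

\bibitem[BFMT]{BFMT}
B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, arXiv:2508.19215.

\bibitem[BCHM]{BCHM}
C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[Blu]{Blu}
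H.~Blum, \emph{On divisors computing MLD's and LCT's}, Bull. Korean Math. Soc. \textbf{58} (2021), 113--132.

\bibitem[CEMS]{CEMS}
A.~Chiecchio, F.~Enescu, L.~E.~Miller and K.~Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu \textbf{17} (2018), 171--206.

\bibitem[DMN]{DMN}
A.~De Stefani, J.~Monta\~no and L.~N\'u\~nez-Betancourt, \emph{Blowup algebras of determinantal ideals in prime characteristic}, J. Lond. Math. Soc. (2) \textbf{110} (2024).

\bibitem[FG]{FG}
O.~Fujino and Y.~Gongyo, \emph{On canonical bundle formulas and subadjunctions}, Michigan Math. J. \textbf{61} (2012), 255--264.

\bibitem[GOST]{GOST}
Y.~Gongyo, S.~Okawa, A.~Sannai and S.~Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. \textbf{24} (2015), 159--182.

\bibitem[GT]{GT}
Y.~Gongyo and S.~Takagi, \emph{Surfaces of globally $F$-regular and $F$-split type}, Math. Ann. \textbf{364} (2016), 841--855.

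\bibitem[GNW]{GNW}
S.~Goto, K.~Nishida and K.-i.~Watanabe, \emph{Non-Cohen--Macaulay symbolic blow-ups for space monomial curves and counterexamples to Cowsik's question}, Proc. Amer. Math. Soc. \textbf{120} (1994), 383--392.

\bibitem[HW]{HW}
N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem[HH]{HH}
M.~Hochster and C.~Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem[LMP]{LMP}
V.~Lakshmibai, V.~B.~Mehta and A.~J.~Parameswaran, \emph{Frobenius splittings and blow-ups}, J. Algebra \textbf{208} (1998), 101--128.

\bibitem[Mus]{Mus}
M.~Musta\c{t}\u{a}, \emph{The non-nef locus in positive characteristic}, in: A celebration of algebraic geometry, Clay Math. Proc. \textbf{18}, Amer. Math. Soc., 2013, 535--551.

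\bibitem[Reg]{Reg}
\emph{On Castelnuovo--Mumford regularity of symbolic powers}, preprint, arXiv:2612.20514.

\bibitem[Rob]{Rob}
P.~Roberts, \emph{A prime ideal in a polynomial ring whose symbolic blow-up is not Noetherian}, Proc. Amer. Math. Soc. \textbf{94} (1985), 589--592.

\bibitem[Sch]{Sch}
K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory \textbf{3} (2009), 907--950.

\bibitem[SS]{SS}
K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010), 863--894.

\bibitem[TW]{TW}
S.~Takagi and K.-i.~Watanabe, \emph{On $F$-pure thresholds}, J. Algebra \textbf{282} (2004), 278--297.

\bibitem[Zhu]{Zhu}
Z.~Zhu, \emph{Log canonical thresholds in positive characteristic}, Math. Z. \textbf{287} (2017), 1235--1253.

\end{thebibliography}

\end{document}
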